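\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\h}{\mathcal H}
\newcommand{\g}{\Gamma}
\newcommand{\Y}{\mathbf Y}
\newcommand{\T}{\mathbf T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Singularities of density at most two]{Soap film singularities of density at most two in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every codimension, the only two-dimensional stationary integral cones of density less than two are the plane, the triple junction and the tetrahedral cone. This answers a question of Colombo, Edelen and Spolaor. At density two, we prove Morgan's angle conjecture for isoclinic planes of dimension at least six, and we give an explicit range of angles for which a pair of planes in $\R^4$ is minimal.
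\end{abstract}

\maketitle

\section{Introduction}

The local shape of a soap film is governed by its tangent cones. For two-dimensional films in $\R^3$, Taylor \cite{Tay} proved that only three cones occur:
\begin{itemize}
\item the plane, of density $1$;
\item the cone $\Y\times\R$, made of three half-planes meeting at equal angles, of density $3/2$;
\item the cone $\T$ over the edges of a regular tetrahedron, of density $\frac3\pi\arccos(-\frac13)\approx1.82$.
\end{itemize}
Her proof starts from the finite list of equiangular geodesic nets in $\Sp^2$. No such list is known in larger spheres. The regularity theory of David \cite{Dav} holds in $\R^N$, but the cones to which it applies have not been classified. The known examples include almost orthogonal unions of planes \cite{Lia1,Lia3}, the product $\Y\times\Y$ \cite{Lia2}, and other products of cones over simplices \cite{HLZ}.

Even the beginning of the list was unknown. Colombo, Edelen and Spolaor \cite{CES} proved a regularity theorem for stationary varifolds near $\T$, and asked whether $\T$ has, in every codimension, the least density among the cones over equiangular nets that have no translation symmetry. Our main result (see Theorem~\ref{thm:main}) gives a positive answer. We show that a two-dimensional stationary integral cone of density $\Theta$ which spans a space of dimension $d$ satisfies
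\begin{equation}\label{eq:intro}
d\le 2\Theta\,,
\end{equation}
and that Taylor's three cones are the only ones with $\Theta<2$. Both statements are sharp, and neither requires minimality. It follows that a two-dimensional integral varifold with bounded mean curvature obeys Plateau's laws at each point of density less than two. Bounds for the dimension in terms of the volume, with non-optimal constants, go back to Cheng, Li and Yau \cite{CLY} for smooth minimal submanifolds. For varifolds of density less than two in $\R^3$ see \cite{RS}, and for area-minimizing currents of density two see \cite{EFM}.

At density two one meets the union of two $m$-planes. Its natural competitor is obtained by pinching the planes together along a disc, which creates a triple junction. Morgan \cite{Mor2} conjectured a criterion for minimality which, for characteristic angles $\alpha_j\in[0,\pi/2]$, amounts to
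\begin{equation}\label{eq:morgan}
\alpha_1+\dots+\alpha_m\ge \tfrac{2\pi}3\,.
\end{equation}
Lawlor \cite{Law1} proved the necessity. Liang \cite{Lia1,Lia3} proved minimality when the angles are close enough to $\pi/2$, by a compactness argument that gives no explicit range. To our knowledge, sufficiency was not known at any point where \eqref{eq:morgan} is an equality. We prove the conjecture when $m\ge6$ and all the angles coincide (see Theorem~\ref{thm:iso}). For $m=2$ we prove minimality whenever both angles are at least $\arccos\frac27\approx73.4^\circ$ (see Theorem~\ref{thm:two}). These two results are partial: we do not settle Morgan's conjecture in the remaining cases.

Triple junctions also appear in the work of Cristoferi \cite{Cri} on triple points of the Mumford--Shah functional. There, the second variation is a quadratic form on functions defined on the arcs and coupled at the junction. Minimality follows by controlling this form along a whole family of configurations, once the tangential part of the motion has been dealt with. We use no theorem of \cite{Cri}, but both features have loose analogues here. In Section~\ref{sec:var} we study the kernel of the corresponding form on a geodesic net. We find that almost every linear function has at least $d$ zeros on the net, and Crofton's formula gives \eqref{eq:intro}. This count imitates the classical lower bound for the degree of a nondegenerate projective curve. In Section~\ref{sec:min} we factor out the motion tangent to the junction, and we check a second order inequality in the normal directions along the whole family of pinched surfaces. The slicing technique used there is due to Lawlor and Morgan \cite{Law2,LM}. Theorem~\ref{thm:two} rests instead on sums of projections, in the tradition of \cite{Mor1,Lia2}.

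\section{Setting}

This section fixes the terminology.

\begin{definition}
A \emph{stationary net} $\g\subset\Sp^{N-1}$ is a finite union of geodesic arcs with disjoint interiors, each with a positive integer multiplicity $\theta$, such that at every vertex
\begin{equation}\label{eq:bal}
\sum_i\theta_i\tau_i=0\,,
\end{equation}
where the $\tau_i$ are the unit tangents of the arcs leaving the vertex. The net is \emph{equiangular} if $\theta\equiv1$ and, after the vertices of degree two are erased, all vertices have degree three.
\end{definition}

By Allard and Almgren \cite{AA}, the two-dimensional stationary integral varifold cones in $\R^N$ are exactly the cones over stationary nets. The density of such a cone is
\[
\Theta=\frac1{2\pi}\int_\g\theta\dd\h^1 .
\]
By the monotonicity formula, its density at any other point is at most $\Theta$. At a vertex of the net that density equals $\frac12\sum_i\theta_i$. Hence $\g$ is equiangular whenever $\Theta<2$.

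\begin{definition}
Let $B\subset\R^N$ be a closed ball. A \emph{deformation} in $B$ is a Lipschitz map $f:\R^N\to\R^N$ with $f(B)\subset B$ which is the identity outside $B$. A closed set $E$ of locally finite $\h^m$ measure is \emph{minimal} (in the sense of Almgren) if
\[
\h^m(E\cap B)\le\h^m\bigl(f(E\cap B)\bigr)
\]
for every ball $B$ and every deformation $f$ in $B$.
\end{definition}

For a cone it suffices to consider the unit ball centered at the origin. From now on $B$ denotes this ball, and $\omega_m$ is the volume of the unit ball of $\R^m$.

Up to an isometry, two transversal $m$-planes in $\R^{2m}=\C^m$ have the form
\begin{equation}\label{eq:planes}
P_\pm=e^{\pm i\alpha_1/2}\R\times\dots\times e^{\pm i\alpha_m/2}\R\,,\qquad 0<\alpha_1\le\dots\le\alpha_m\le\tfrac\pi2\,.
\end{equation}
They are \emph{isoclinic} if all the $\alpha_j$ are equal. We write $D_\pm:=P_\pm\cap B$.

\section{Preliminary results}

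\subsection{Geometric preliminaries}
The first lemma can be read off from the list in \cite{Tay}. We include a direct proof.

\begin{lemma}\label{lem:S2}
Let $\g\subset\Sp^2$ be a connected equiangular net with $\h^1(\g)\le4\pi$. Then the cone over $\g$ is a plane, $\Y\times\R$ or $\T$.
\end{lemma}

\begin{proof}
If there is no vertex, $\g$ is a great circle. Otherwise the faces of $\g$ are convex spherical polygons with all angles equal to $2\pi/3$. A face with $k$ sides has area $(6-k)\pi/3$, so $2\le k\le5$.

Suppose that some face has two sides. These are half great circles. An adjacent face is convex and has a side of length $\pi$, so it is a lune as well. Hence the cone is $\Y\times\R$.

Otherwise, let $n_k$ be the number of faces with $k$ sides. Adding the areas gives
\[
3n_3+2n_4+n_5=12\,.
\]
A triangle has perimeter $3\arccos(-\frac13)>5.73$. By the spherical isoperimetric inequality $L^2\ge A(4\pi-A)$, a quadrilateral has perimeter at least $\sqrt{20}\,\pi/3>4.68$, and a pentagon at least $\sqrt{11}\,\pi/3>3.47$. If $n_3\le2$, then
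\[
2\h^1(\g)\ge5.73\,n_3+2.34\,(12-3n_3)\ge25.5>8\pi\,.
\]
If $n_3=3$, then $(n_4,n_5)$ is $(1,1)$ or $(0,3)$, and
\[
2\h^1(\g)\ge17.19+4.68+3.47=25.34>8\pi\,.
\]
Thus $n_3=4$, and the cone is $\T$.
\end{proof}

The second lemma is the classical Steiner problem for three points.

\begin{lemma}\label{lem:steiner}
Let $0<\gamma\le2\pi/3$. Every compact connected set in $\C$ containing $0$, $e^{i\gamma/2}$ and $e^{-i\gamma/2}$ has length at least $2\cos(\frac\pi3-\frac\gamma2)$. Equality holds for the three segments joining these points to the real number $s_\gamma:=\cos\frac\gamma2-\frac1{\sqrt3}\sin\frac\gamma2$.
\end{lemma}

\begin{proof}
Call the three points $a_0,a_1,a_2$. A compact connected set of finite length is arcwise connected. So it contains three non-overlapping arcs, possibly degenerate, which join some point $p$ to the $a_j$. The unit vectors $t_0=-1$, $t_1=e^{i\pi/3}$, $t_2=e^{-i\pi/3}$ have zero sum. Therefore
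\[
\sum_j|a_j-p|\ge\sum_j(a_j-p)\cdot t_j=2\cos\bigl(\tfrac\pi3-\tfrac\gamma2\bigr),
\]
with equality for $p=s_\gamma$.
\end{proof}

\subsection{Properties of the slicing map}\label{sec:Pi}
For $z\in\C^m$ let $q(z):=z_1^2+\dots+z_m^2$, and let $\mathcal Q:=\{q=0\}$. If $z\notin\mathcal Q$, choose $\phi$ with $e^{-2i\phi}q(z)>0$. Then
\begin{equation}\label{eq:dec}
z=e^{i\phi}(\rho e+iy)\,,\qquad e\in\Sp^{m-1},\quad y\in\R^m,\quad y\cdot e=0\,,\quad |y|<\rho\,.
\end{equation}
The pair $(e^{i\phi},e)$ is unique up to a common sign. Thus $\Pi(z):=[e]$ defines a smooth map $\Pi:\C^m\setminus\mathcal Q\to\RP^{m-1}$. We give $\RP^{m-1}$ the metric induced by the unit sphere, so its volume is $m\omega_m/2$.

\begin{lemma}\label{lem:jac}
Let $J\Pi$ be the $(m-1)$-dimensional Jacobian of $\Pi$, and set
\[
g(z):=|q(z)|^{\frac m2-1}|z|\,.
\]
With $t:=|y|/\rho\in[0,1)$ we have
\begin{equation}\label{eq:jac}
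g\,J\Pi=(1-t^2)^{\frac m2-2}(1+t^2)\,.
\end{equation}
In particular $g\,J\Pi\le1$ if $m\ge6$.
\end{lemma}

\begin{proof}
Both $\Pi$ and $g$ are invariant under multiplication by $e^{i\phi}$, so we may assume $\phi=0$. The line $\Pi(z)$ is the top eigenspace of the real matrix $\re(z\otimes\bar z)$. At our point this matrix is $\rho^2e\otimes e+y\otimes y$, with eigenvalues $\rho^2,|y|^2,0,\dots,0$.

Complete $e$ to an orthonormal basis $e,e_2,\dots,e_m$ with $y=|y|e_2$. Under a variation $\dot z=\dot x+i\dot y$, first order perturbation of a simple eigenvector gives
\[
\dot e\cdot e_2=\frac{\rho\,\dot x\cdot e_2+|y|\,\dot y\cdot e}{\rho^2-|y|^2}\,,\qquad
\dot e\cdot e_j=\frac{\dot x\cdot e_j}{\rho}\quad(j\ge3)\,.
\]
These linear forms are mutually orthogonal. Since $|q|=\rho^2-|y|^2$ and $|z|^2=\rho^2+|y|^2$, we obtain $J\Pi=\rho^{2-m}|z|/|q|$, and \eqref{eq:jac} follows. For $m\ge6$ its right-hand side is at most $1-t^4$.
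\end{proof}

\section{First and second variation}\label{sec:var}

Let $\g\subset\Sp^{N-1}$ be a stationary net. We call $\varphi:\g\to\R$ \emph{admissible} if it is continuous and piecewise $C^1$ on each arc. A prime denotes the derivative in arc length. We move $\g$ in a new direction $e_{N+1}$ by setting
\[
\Phi_t(x):=\cos(t\varphi(x))\,x+\sin(t\varphi(x))\,e_{N+1}\in\Sp^N .
\]
The velocity has no tangential part, even at the junctions. The weighted length of $\Phi_t(\g)$ is
\[
\int_\g\theta\sqrt{\cos^2(t\varphi)+t^2(\varphi')^2}\dd\h^1 .
\]
At $t=0$ its first derivative vanishes and its second derivative is $Q(\varphi,\varphi)$, where
\[
Q(\varphi,\psi):=\int_\g\theta\,(\varphi'\psi'-\varphi\psi)\dd\h^1 .
\]

\begin{lemma}\label{lem:var}
Let $u$ be the restriction to $\g$ of a linear function. Then, for all admissible $\psi$ and $w$,
\begin{equation}\label{eq:ker}
Q(u,\psi)=0\,,\qquad\qquad Q(uw,uw)=\int_\g\theta\,u^2(w')^2\dd\h^1 .
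\end{equation}
\end{lemma}

\begin{proof}
On each arc $u''=-u$. After an integration by parts, a vertex $x$ contributes $-\psi(x)\,u(\sum_i\theta_i\tau_i)$, which is zero by \eqref{eq:bal}. This proves the first identity. The second follows from the first with $\psi=uw^2$, because $((uw)')^2=u^2(w')^2+u'(uw^2)'$.
\end{proof}

The next proposition is the key step. It says that a generic hyperplane section of a net cannot be too small.

\begin{proposition}\label{prop:zeros}
Let $\g\subset\Sp^{d-1}$ be a connected stationary net which spans $\R^d$. Let $u$ be a linear function that vanishes at no vertex and on no arc. Then $u$ has at least $d$ zeros on $\g$.
\end{proposition}

\begin{proof}
Let $Z:=\g\cap\{u=0\}$. This is a finite set, and $u'\ne0$ on it. It is not empty, since $\g$ is connected and $\int_\g\theta u\dd\h^1=-Q(u,1)=0$.

\emph{Step 1: $Z$ spans the hyperplane $\{u=0\}$.} Let $v$ be a linear function vanishing on $Z$. The zeros of $u$ are simple and lie in the interior of the arcs, so $w:=v/u$ extends to an admissible function. By \eqref{eq:ker},
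\[
0=Q(v,v)=\int_\g\theta\,u^2(w')^2\dd\h^1 .
\]
Since $\g$ is connected, $w$ is a constant $c$. Since $\g$ spans $\R^d$, we get $v=cu$ on $\R^d$. This proves the claim.

\emph{Step 2: the points of $Z$ are linearly dependent.} Let $v$ be any linear function and let $u_+:=\max\{u,0\}$. By \eqref{eq:ker} we have $Q(v,u_+)=0$. Now integrate by parts on $\{u>0\}$, moving the derivative from $v$ to $u$. The vertices contribute nothing, by \eqref{eq:bal}, and we are left with
\[
0=Q(u_+,v)=-\sum_{z\in Z}\theta(z)\,|u'(z)|\,v(z)\,.
\]
Hence $\sum_{z\in Z}\theta(z)|u'(z)|\,z=0$, with positive coefficients.

A linearly dependent set that spans a space of dimension $d-1$ has at least $d$ elements.
\end{proof}

\section{A classification result}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\mathbf C$ be a nonzero two-dimensional stationary integral cone in $\R^N$. Let $\Theta$ be its density and $d$ the dimension of its linear span. Then
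\[
d\le2\Theta\,.
\]
If $\Theta<2$, then $\mathbf C$ has multiplicity one and is, up to a rotation, a plane, $\Y\times\R$ or $\T$.
\end{theorem}

\begin{proof}
Let $\g$ be the net of $\mathbf C$.

\emph{Step 1: the inequality.} Assume first that $\g$ is connected, and identify its span with $\R^d$. Choose $a$ uniformly at random in $\Sp^{d-1}$. The projection of $a$ on the plane of an arc has a uniformly distributed direction. So the expected number of zeros of $x\mapsto a\cdot x$ on an arc of length $\ell$ is $\ell/\pi$. Proposition~\ref{prop:zeros} applies to almost every $a$, and therefore
\[
2\pi\Theta\ge\h^1(\g)\ge\pi d\,.
\]
In general each component of $\g$ is a stationary net, and $d$ is at most the sum of the dimensions spanned by the components. We conclude by adding the corresponding inequalities.

\emph{Step 2: the classification.} Let $\Theta<2$. Then $\g$ is equiangular and $\h^1(\g)<4\pi$. By Step 1 each component has length at least $2\pi$, so $\g$ is connected. Again by Step 1, $d\le3$. Thus $\g$ lies in a great two-sphere, and Lemma~\ref{lem:S2} applies.
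\end{proof}

\begin{remark}
Equality $d=2\Theta$ holds, for every $d\ge2$, for the product of a line with the cone over the $d$ vertices of a regular simplex of $\R^{d-1}$. The threshold $\Theta<2$ cannot be raised, since any pair of planes has density two.

In particular, a cone over an equiangular net with no translation symmetry is either $\T$ or has density at least two. This answers the question of \cite{CES}.
\end{remark}

\section{Two minimality results at density two}\label{sec:min}

Throughout this section $P_\pm$ are the planes \eqref{eq:planes}. Given a deformation $f$ in $B$, we set
\[
F:=f(D_+\cup D_-)\,.
\]
This is a compact $m$-rectifiable set.

\subsection{Isoclinic planes}

For isoclinic planes we can compute the least area exactly.

\begin{theorem}\label{thm:iso}
Let $m\ge6$, $\alpha_1=\dots=\alpha_m=\alpha$ and $\gamma:=\min\{m\alpha,2\pi/3\}$. Then
\begin{equation}\label{eq:iso}
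\min_f\h^m(F)=2\omega_m\cos\Bigl(\frac\pi3-\frac\gamma2\Bigr).
\end{equation}
In particular, $P_+\cup P_-$ is minimal if and only if $m\alpha\ge2\pi/3$.
\end{theorem}

\emph{Heuristics.} A curve $c$ in $\C$ generates the surface $\{ce:e\in\Sp^{m-1}\}$, whose area is $\omega_m$ times the length of the curve $c^m$. Among such surfaces the problem is that of Lemma~\ref{lem:steiner}. They all lie in the set $\{y=0\}$ of \eqref{eq:dec}. Along this whole family, the quantity \eqref{eq:jac} equals $1-\frac{m-6}2t^2+O(t^4)$. Its sign will show that leaving the family does not pay.

\begin{proof}
\emph{Step 1: a map on each slice.} Define $h:\C\to\C$ by $h(re^{i\phi}):=r^mk(\phi)$ for $|\phi|\le\pi$, where
\[
k(\phi):=
\begin{cases}
e^{i\gamma\phi/\alpha}&\text{if }|\phi|\le\frac\alpha2\,,\\[2pt]
e^{\pm i\gamma/2}\cos\bigl(m(|\phi|-\frac\alpha2)\bigr)&\text{if }\frac\alpha2\le\pm\phi\le\frac\alpha2+\frac\pi{2m}\,,\\[2pt]
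0&\text{otherwise.}
\end{cases}
\]
This map is locally Lipschitz, and the operator norm of $Dh$ is at most $mr^{m-1}$. Indeed, in the first region the radial and angular derivatives are orthogonal, and $\gamma/\alpha\le m$. In the second, $h(\zeta)=e^{\pm i\gamma/2}\re(e^{\mp im\alpha/2}\zeta^m)$. Moreover $h=0$ on the closed left half-plane, since $\frac\alpha2+\frac\pi{2m}<\frac\pi2$.

Fix $e\in\Sp^{m-1}$ and let $S_e:=\Pi^{-1}([e])$. For $z\in S_e$ we use \eqref{eq:dec} with this $e$, and set $\zeta(z):=e^{i\phi}|q(z)|^{1/2}$. On $\mathcal Q$ we set $\zeta:=0$. Then $\zeta$ is continuous on $S_e\cup\mathcal Q$. Near a point of $S_e$ it is the restriction of a holomorphic square root of $q$, whose differential has norm $|z|\,|q|^{-1/2}$.

It follows that the maps $H_1:=h(\zeta)$ and $H_2:=h(-\zeta)$ have local Lipschitz constant at most $mg(z)$ at each $z\in S_e$. The sets $\{H_1\ne0\}$ and $\{H_2\neq0\}$ are disjoint. Hence
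\begin{equation}\label{eq:slice}
m\int_{F\cap S_e}g\dd\h^1\ge\h^1\bigl(H_1(F\cap S_e)\bigr)+\h^1\bigl(H_2(F\cap S_e)\bigr).
\end{equation}

\emph{Step 2: the length of a slice.} By Lemma~\ref{lem:conn}, for each sign there is a compact connected subset of $F\cap(S_e\cup\mathcal Q)$ which contains $e^{\pm i\alpha/2}e$ and meets $\mathcal Q\cup\{-e^{\pm i\alpha/2}e\}$. Its image under $H_1$ joins $e^{\pm i\gamma/2}$ to $0$. So $H_1(F\cap S_e)\cup\{0\}$ contains a set as in Lemma~\ref{lem:steiner}. Replacing $e$ by $-e$ gives the same conclusion for $H_2$. Thus the right-hand side of \eqref{eq:slice} is at least $4\cos(\frac\pi3-\frac\gamma2)$.

\emph{Step 3: the lower bound.} The Jacobian of the restriction of $\Pi$ to $F\setminus\mathcal Q$ is at most $J\Pi$. By Lemma~\ref{lem:jac} and the coarea formula \cite[3.2.22]{Fed},
\[
\h^m(F)\ge\int_{F\setminus\mathcal Q}g\,J\Pi\dd\h^m
\ge\int_{\RP^{m-1}}\int_{F\cap S_e}g\dd\h^1\dd[e]
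\ge\frac{m\omega_m}2\cdot\frac4m\cos\Bigl(\frac\pi3-\frac\gamma2\Bigr).
\]

\emph{Step 4: the upper bound.} If $m\alpha\ge2\pi/3$, the identity attains \eqref{eq:iso}. Otherwise $\gamma=m\alpha$ and $s_\gamma>0$. Consider the broken lines from $0$ through $s_\gamma$ to $e^{\pm i\gamma/2}$. Let $c_\pm:[0,1]\to\C$ be Lipschitz parametrizations of their principal $m$-th roots, with $c_\pm(0)=0$ and $c_\pm(1)=e^{\pm i\alpha/2}$. Set
\[
f(re^{\pm i\alpha/2}e):=c_\pm(r)\,e\,,\qquad 0\le r\le1,\quad e\in\Sp^{m-1},
\]
and let $f$ be the identity outside $B$. This map is Lipschitz. We extend it to $\C^m$ and, inside $B$, compose it with the nearest point projection onto $B$. The result is a deformation.

The map $(r,e)\mapsto c(r)e$ has Jacobian $|c'||c|^{m-1}$, and the two curves share their first part. Hence $\h^m(F)$ is at most $\omega_m$ times the length of the three segments of Lemma~\ref{lem:steiner}. This proves \eqref{eq:iso}.
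\end{proof}

\subsection{Two planes in $\R^4$}

For $m=2$ the quantity \eqref{eq:jac} exceeds one, and we argue differently. We use that the symmetric difference of the two deformed discs spans the sum of their boundaries modulo two.

\begin{theorem}\label{thm:two}
If $m=2$ and $\cos\alpha_1\le\frac27$, then $P_+\cup P_-$ is minimal.
\end{theorem}

\begin{proof}
\emph{Step 1: choice of the forms.} For $a,b\in\C$ consider the real two-form
\[
[a,b]:=\tfrac12\re\bigl(\bar a\,\mathrm d\bar z_1\wedge\mathrm dz_2+\bar b\,\mathrm dz_1\wedge\mathrm dz_2\bigr).
\]
By Hadamard's inequality its comass is at most $\frac12(|a|+|b|)$. The area form of the plane $e^{i\phi_1}\R\times e^{i\phi_2}\R$, pulled back by the orthogonal projection, is $[e^{i(\phi_2-\phi_1)},e^{i(\phi_1+\phi_2)}]$. So $[a,b]$ is a multiple of such a form whenever $|a|=|b|$.

Let $\delta:=(\alpha_2-\alpha_1)/2$ and $\sigma:=(\alpha_1+\alpha_2)/2$. Our assumption gives
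\begin{equation}\label{eq:small}
0\le\sin\delta\le\tfrac27\,,\qquad0\le\cos\sigma\le\tfrac27\,.
\end{equation}
The forms of $P_\pm$ and of $P_\pm^\perp$ are
\[
\eta_\pm:=[e^{\pm i\delta},e^{\pm i\sigma}]\,,\qquad\eta_\pm^\perp:=[e^{\pm i\delta},-e^{\pm i\sigma}]\,.
\]
Define
\[
\ell_\pm:=\eta_\pm+\lambda\eta_\pm^\perp-\tfrac12\eta_\mp^\perp\,,\qquad
\lambda:=\frac{\cos\alpha_1\cos\alpha_2}{2-\sin\alpha_1\sin\alpha_2}\in\bigl[0,\tfrac4{49}\bigr].
\]
Then $\ell_+=[a,b]$ and $\ell_-=[\bar a,\bar b]$, with
\[
a=(1+\lambda)e^{i\delta}-\tfrac12e^{-i\delta}\,,\qquad b=(1-\lambda)e^{i\sigma}+\tfrac12e^{-i\sigma}\,.
\]
We compute
\[
|a|^2-|b|^2=4\lambda-2\cos\alpha_1\cos\alpha_2-2\lambda\sin\alpha_1\sin\alpha_2=0\,.
\]
Thus each of $\ell_\pm$ is a multiple of the form of a plane.

\emph{Step 2: pointwise estimates.} We claim that on every unit simple two-vector
\begin{equation}\label{eq:point}
|\ell_+|+|\ell_-|\le1\,,\qquad\quad|\ell_\pm|+\tfrac12|\eta_+^\perp|+\tfrac12|\eta_-^\perp|\le1\,.
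\end{equation}
By \eqref{eq:small}, the comasses of $\ell_++\ell_-$ and $\ell_+-\ell_-$ are at most, respectively,
\begin{align*}
(\tfrac12+\lambda)\cos\delta+(\tfrac32-\lambda)\cos\sigma&\le\tfrac{13}{14}+\tfrac57\lambda<1\,,\\
(\tfrac32+\lambda)\sin\delta+(\tfrac12-\lambda)\sin\sigma&\le\tfrac{13}{14}\,.
\end{align*}
This proves the first inequality.

For the second it suffices, by symmetry, to treat $\ell_+$. The four choices of signs give the forms
\[
\eta_++\mu\eta_+^\perp\qquad\text{and}\qquad\eta_++\mu\eta_+^\perp-\eta_-^\perp\,,\qquad\mu=\lambda\pm\tfrac12\,.
\]
Note that $|\mu|\le\frac35$. The first form has comass at most $\frac12(|1+\mu|+|1-\mu|)=1$. The second equals $[a',b']$, where
\[
|a'|^2=\mu^2+4(1+\mu)\sin^2\delta\,,\qquad|b'|^2=\mu^2+4(1-\mu)\cos^2\sigma\,.
\]
Both numbers are at most $\frac9{25}+\frac{32}5\cdot\frac4{49}<1$. This proves \eqref{eq:point}.

\emph{Step 3: conclusion.} Let $F_\pm\subset F$ be the set of points that have an odd number of preimages in $D_\pm$ under $f$. We evaluate forms on the approximate tangent planes of $F$. Lemma~\ref{lem:par} and the area formula give
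\[
\int_{F_\pm}|\ell_\pm|\dd\h^2\ge\pi\,|\ell_\pm(P_\pm)|\,.
\]
Let $G$ be the symmetric difference of $F_+$ and $F_-$. The projection onto $P_\mp^\perp$ sends $D_\mp$ to a point. By Lemma~\ref{lem:par}, applied to both discs, almost every point in the projection of $D_\pm$ has an odd number of preimages in $G$. Hence
\[
\int_G|\eta_\mp^\perp|\dd\h^2\ge\pi\,|\eta_\mp^\perp(P_\pm)|\,.
\]
We use the first inequality of \eqref{eq:point} on $F_+\cap F_-$ and the second on $G$, and obtain
\begin{align*}
\h^2(F)&\ge\sum_\pm\Bigl(\int_{F_\pm}|\ell_\pm|\dd\h^2+\frac12\int_G|\eta_\mp^\perp|\dd\h^2\Bigr)\\
&\ge\pi\sum_\pm\bigl|(\eta_\pm+\lambda\eta_\pm^\perp)(P_\pm)\bigr|=2\pi=\h^2(D_+\cup D_-)\,.\qedhere
\end{align*}
\end{proof}

\section{Application}

\subsection{Plateau's laws below density two}

\begin{proposition}\label{prop:reg}
Let $V$ be a two-dimensional integral varifold in an open subset of $\R^N$, with no boundary and with locally bounded generalized mean curvature $H$. Near each point of its support where the density is less than two, the support is a $C^{1,\mu}$ perturbation of a plane, of $\Y\times\R$ or of $\T$.

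This holds at every point of the support if $V$ is defined in all of $\R^N$, has compact support and satisfies $\frac14\int|H|^2\dd\|V\|<8\pi$.
\end{proposition}

\begin{proof}
A tangent cone at such a point is stationary and integral, and has density less than two. Apply Theorem~\ref{thm:main} and then Theorem~\ref{thm:eps}. For the last statement, recall the Li--Yau inequality for varifolds \cite[Appendix]{KS}: the density at every point is at most $\frac1{16\pi}\int|H|^2\dd\|V\|$.
\end{proof}

\subsection{A non-integrable cone}
The regularity theorem of \cite{CES} requires every linear compatible Jacobi field of the cone to come from a rotation. Such a field is normal and linear on each face. Along each singular ray it is the projection of a single vector, and its three conormal derivatives have zero sum. It is asked in \cite{CES} whether these fields always come at least from a family of nets. We show that this fails at density $9/4$.

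The net of $\Y\times\Y\subset\R^2\times\R^2$ has three vertices $x_j\in\R^2\times\{0\}$ and three vertices $y_k\in\{0\}\times\R^2$, with $\sum x_j=\sum y_k=0$. Each $x_j$ is joined to each $y_k$.

\begin{proposition}
The cone $\Y\times\Y$ has linear compatible Jacobi fields which do not come from rotations. However, every equiangular net in $\Sp^3$ with the same graph and with sufficiently close vertices and arcs is a rotated copy of its net.
\end{proposition}

\begin{proof}
\emph{Step 1: the fields.} Let $A:\{0\}\times\R^2\to\R^2\times\{0\}$ be linear and nonzero. Let $\pi_j$ be the projection onto $x_j^\perp$. On the face spanned by $x_j$ and $y_k$ define
\[
v(sx_j+ty_k):=t\,\pi_jAy_k\,.
\]
This field vanishes on the rays through the $x_j$. On the ray through $y_k$ it is the normal projection of $tAy_k$. The conormal derivatives have zero sum, because $\sum_k\pi_jAy_k=0$ and $v$ does not depend on $s$. A skew-symmetric matrix inducing $v$ would vanish on $\R^2\times\{0\}$ and map each $y_k$ to $Ay_k$. This forces $A=0$.

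\emph{Step 2: rigidity.} Now let $x_j,y_k$ be the vertices of a nearby net. Set $c_{jk}:=x_j\cdot y_k$ and $w_{jk}:=(1-c_{jk}^2)^{-1/2}$. Condition \eqref{eq:bal} reads
\[
\sum_kw_{jk}y_k=d_jx_j\,,\qquad\sum_jw_{jk}x_j=d_k'y_k\,,
\]
where $d_j:=\sum_kw_{jk}c_{jk}$ and $d_k':=\sum_jw_{jk}c_{jk}$. The six vertices span $\R^4$, so the matrix
\[
\begin{pmatrix}-\operatorname{diag}(d_j)&W\\W^T&-\operatorname{diag}(d_k')\end{pmatrix},\qquad W:=(w_{jk})\,,
\]
has rank at most two. Its minor with rows $x_1,y_1,x_2$ and columns $x_1,y_1,x_3$ is $d_1w_{21}w_{31}$. Hence $d_1=0$, and in the same way all the $d_j$ and $d_k'$ vanish. Then $W$ has rank one. So $\log(1-c_{jk}^2)$ is the sum of a function of $j$ and a function of $k$.

Suppose that there are such nets with $c\ne0$ and $c\to0$. A limit $\kappa\neq0$ of $c/|c|$ has zero row and column sums, and $\kappa_{jk}^2$ is the sum of a function of $j$ and a function of $k$. By the first property,
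\[
\kappa_{jk}=\re\bigl(a\,\xi^{j+k}+b\,\xi^{j-k}\bigr),\qquad\xi:=e^{2\pi i/3},
\]
for some $a,b\in\C$. The Fourier coefficients of $\kappa_{jk}^2$ at the frequencies $(2,2)$ and $(2,-2)$ are $a^2/4$ and $b^2/4$. By the second property they vanish, a contradiction.

So $c=0$ for all nearby nets. Then $w_{jk}=1$, and the $x_j$ and the $y_k$ are equiangular triples in two orthogonal planes.
\end{proof}

\section{Appendix}

\subsection{Regularity results}
The following statement collects the theorems of Allard \cite{All} for the plane, of Simon \cite{Sim} for $\Y\times\R$, and of Colombo, Edelen and Spolaor \cite[Theorem 1.2]{CES} for $\T$. The last paper also removes the assumption, made in \cite{Sim}, that the varifold belongs to a multiplicity one class.

\begin{theorem}\label{thm:eps}
Let $V$ be a two-dimensional integral varifold in an open subset of $\R^N$, with no boundary and with bounded generalized mean curvature. Suppose that some tangent cone of $V$ at $x$ is a rotation of a plane, of $\Y\times\R$ or of $\T$, with multiplicity one. Then near $x$ the support of $V$ is a $C^{1,\mu}$ perturbation of that cone, for some $\mu>0$.
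\end{theorem}

\subsection{Technical results}
Both lemmas below are consequences of degree theory modulo two. In them $f$ is a deformation in $B$, and $D$ is one of the discs $D_\pm$.

\begin{lemma}\label{lem:conn}
Let $P_\pm$ be isoclinic, let $e\in\Sp^{m-1}$, and let $p$ be one of the two points of $\partial D$ with $\Pi(p)=[e]$. Then $f(D)\cap(S_e\cup\mathcal Q)$ has a compact connected subset which contains $p$ and meets $\mathcal Q\cup\{-p\}$.
\end{lemma}

\begin{proof}
Let $Z:=D\cap f^{-1}(\mathcal Q)$ and $\Psi:=\Pi\circ f$ on $D\setminus Z$. The set $K:=Z\cup\Psi^{-1}([e])$ is compact. Since $f$ is the identity on $\partial D$, it suffices to show that the component of $p$ in $K$ meets $Z\cup\{-p\}$.

Suppose that it does not. In a compact metric space, a component is the intersection of the open and closed sets containing it. So $K$ is the disjoint union of compact sets $K_1\ni p$ and $K_2\supset Z\cup\{-p\}$. Take a smooth function $\chi$ equal to $1$ near $K_1$ and to $0$ near $K_2$. Let $s\in(0,1)$ be a regular value of $\chi|_D$ and of $\chi|_{\partial D}$.

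Then $U:=D\cap\{\chi\ge s\}$ is a compact topological manifold with boundary, and $\Psi$ is continuous on $U$. Hence $\Psi:\partial U\to\RP^{m-1}$ has degree zero modulo two. But $p$ is the only preimage of $[e]$ in $\partial U$, and near $p$ this map is a homeomorphism. So the degree is one, a contradiction.
\end{proof}

\begin{lemma}\label{lem:par}
Let $m=2$, and let $F_D$ be the set of points with a finite, odd number of preimages in $D$ under $f$. Let $\pi_L$ be the orthogonal projection onto a two-plane $L$. For almost every $y\in L$ the set $F_D\cap\pi_L^{-1}(y)$ is finite, and it has an odd number of points if and only if $y\in\pi_L(D)$.
\end{lemma}

\begin{proof}
The set $F_D$ is $\h^2$-measurable by \cite[2.10.10]{Fed}. For almost every $y$, the Lipschitz map $\pi_L\circ f:D\to L$ has finitely many preimages of $y$, and their number has the parity of its degree at $y$ (see \cite[4.1.26]{Fed}). This map equals $\pi_L$ on $\partial D$. So, for almost every $y$, the degree is $\pm1$ if $y\in\pi_L(D)$ and $0$ otherwise. Grouping the preimages according to their image under $f$, we see that their number has the same parity as the number of points of $F_D\cap\pi_L^{-1}(y)$.
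\end{proof}

\end{document}
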